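\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\uueg}{\underline{\underline E}G}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Skeleta of the classifying space for virtually cyclic subgroups]{On the low-dimensional skeleta of the classifying space for the family of virtually cyclic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

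\begin{abstract}
Von Puttkamer and Wu conjectured that a finitely presented group is virtually cyclic if its classifying space for the family of virtually cyclic subgroups has a model with finite $0$-skeleton. We disprove this. Our example has a finite aspherical presentation and is covered by the conjugates of two cyclic subgroups. We also find an obstruction in the $1$-skeleton. It proves the conjecture of Juan-Pineda and Leary for every group containing a copy of $\BZ^2$ on which some translation length function is non-zero.
\end{abstract}

\maketitle

\section*{Introduction}

A model for $\uueg$ is a $G$-CW-complex in which the fixed point set of a subgroup is contractible if the subgroup is virtually cyclic, and empty if it is not. Such a complex, or one of its skeleta, is called finite if it has finitely many orbits of cells. The following appears as \cite[Conjecture 1]{JL}.

\begin{conjA}[Juan-Pineda and Leary]
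Only virtually cyclic groups admit a finite model for $\uueg$.
\end{conjA}

This holds for hyperbolic groups \cite{JL} and for elementary amenable groups \cite{KMN,GW}. The main theorem of von Puttkamer and Wu \cite{vPW1} covers HNN extensions of free groups of finite rank, one-relator groups, acylindrically hyperbolic groups, $3$-manifold groups, and CAT(0) groups containing a rank-one isometry or $\BZ^2$. They later added linear groups \cite{vPW2} and Artin groups \cite{vPW3}. Barnea, Camina, Ershov and Lewis settled the residually finite case \cite{BCEL}. Nearly all of these proofs use only the $0$-skeleton. By \cite[Lemma 1.3]{vPW1}, it can be chosen finite exactly when $G$ has the following property.

\begin{itemize}
\item[(BVC)] \emph{There are finitely many virtually cyclic subgroups of $G$ such that each virtually cyclic subgroup can be conjugated into one of them.}
\end{itemize}

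\noindent A group with a finite model for $\uueg$ is finitely presented. So the main theorem of \cite{vPW1} led to the following strengthening of Conjecture A.

\begin{conjB}[von Puttkamer and Wu]
Every finitely presented group with BVC is virtually cyclic.
\end{conjB}

Our main result is that Conjecture B is false, already in geometric dimension two.

\begin{thmI}[\ref{main}]
There is a group $G$ with a finite $2$-dimensional $K(G,1)$ and an epimorphism $\chi\colon G\to\BZ$ with infinite kernel, such that two non-trivial elements of $G$ are conjugate if and only if they have the same image under $\chi$. In particular, $G$ is finitely presented, has BVC and is not virtually cyclic.
\end{thmI}

Thus Conjecture A cannot be deduced from BVC, even together with a finite model for $EG$. Our second result uses the $1$-skeleton instead. For an isometric action on a metric space, write $\tau(g)=\lim_n d(x,g^nx)/n$ for the translation length.

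\begin{thmII}[\ref{oneskeleton}]
Suppose that $\uueg$ has a model with finite $1$-skeleton. Then, for every isometric action of $G$, the function $\tau$ vanishes on every subgroup isomorphic to $\BZ^2$.
\end{thmII}

As far as Conjecture A is concerned, this removes the curvature, properness and semi-simplicity assumptions from the result on $\BZ^2$ subgroups in \cite[Section 4]{vPW1}. It applies, for instance, to all semihyperbolic groups containing $\BZ^2$.

\begin{rem*}
\begin{enumerate}
\item We do not settle Conjecture A. By Theorem II, the group in Theorem I has no model for $\uueg$ with finite $1$-skeleton (Corollary \ref{notA}).
\item Finitely generated groups with BVC that are not virtually cyclic were found by Ivanov \cite[Theorem 41.2]{Ol} and Osin \cite{Os}. Examples of the form $H\rtimes\BZ$ appear in \cite[Theorem III]{vPW2}. These come from infinite sequences of small cancellation quotients, which do not yield finite presentations.
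\item Theorem I also answers \cite[Question B]{vPW2}, the analogue of Conjecture B for cyclic subgroups, in the negative. Moreover, it gives a finitely presented group with exponential growth and linear conjugacy growth.
\end{enumerate}
\end{rem*}

Our example is an ascending HNN extension of the limit of a tower of Higman embeddings. Several ingredients are borrowed. Making elements conjugate by stable letters goes back to \cite{HNN}. Ascending HNN extensions were used to obtain finite presentations by Grigorchuk \cite{Gr} and by Ol'shanskii and Sapir \cite{OS}. Our simulation of a machine is modelled on Aanderaa and Cohen \cite{AC}, and the first aspherical Higman embedding is due to Sapir \cite{Sa}. The main difficulty here is that the machine has to solve the word problem of the group it defines. We deal with this by the recursion theorem and a contraction argument, similar in spirit to those for self-similar groups \cite{Ne}.

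Section \ref{sec:one} proves Theorem II and is independent of the construction. Section \ref{sec:length} develops length functions on HNN extensions. We describe the embedding in Section \ref{sec:emb}, iterate it in Section \ref{sec:tower}, and prove Theorem I in Section \ref{sec:main}.

\section{Groups admitting a finite $1$-skeleton for $\uueg$}\label{sec:one}

In this section we show that a finite $1$-skeleton controls the extraction of roots outside a finite set of primes. We then compare roots with translation lengths.

Let $X$ be a model for $\uueg$ with finite $1$-skeleton. We can choose $N\geq1$ with two properties. First, every vertex stabilizer $G_v$ has a normal subgroup $C_v$, trivial or infinite cyclic, whose index divides $N$. Second, $[G_v:G_e]!$ divides $N$ for every edge $e$ at $v$ with $G_e$ infinite. Then the $N$-th power of any element of $G_v$ lies in $C_v$ and in each such $G_e$. In particular, the order of any torsion element divides $N$.

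Let $g\in G_v$ have infinite order. Write $C_v=\langle z\rangle$ and $g^N=z^k$. Then
\begin{equation}\label{index}
N\,[G_v:\langle g\rangle]=|k|\,[G_v:C_v].
\end{equation}
Let $\nu(g)$ be the largest divisor of $[G_v:\langle g\rangle]$ that is prime to $N$. It does not depend on $v$, since the $1$-skeleton of $X^g$ is connected.

\begin{lem}\label{roots}
Let $g$ have infinite order and let $m\geq 1$ be prime to $N$. Then $g$ has an $m$-th root if and only if $m$ divides $\nu(g)$, and such a root is unique.
\end{lem}

\begin{proof}
If $g=h^m$, then $\nu(g)=m\nu(h)$. Conversely, let $m$ divide $\nu(g)$. Then $m$ divides $k$ by \eqref{index}. The element $g$ normalizes $\langle z\rangle$ and centralizes $z^k$, so it commutes with $z$. If $aN+bm=1$, then $z^{ak/m}g^b$ is an $m$-th root of $g$.

Any $m$-th root $h$ satisfies $h=(h^N)^ag^b$. Hence, if $h$ fixes a vertex, it fixes all edges of $X^g$ at that vertex. By connectedness $h$ fixes $v$. So $h^N$ is the unique $m$-th root of $g^N$ in $C_v$, and this determines $h$.
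\end{proof}

\begin{thm}\label{oneskeleton}
For every isometric action of $G$, the translation length $\tau$ vanishes on every subgroup $A\cong\BZ^2$.
\end{thm}

\begin{proof}
By \eqref{index}, we have $\tau(g)=[G_v:\langle g\rangle]\,\tau_v$ for $g\in G_v$ of infinite order, where $\tau_v$ depends only on the orbit of $v$. Hence the positive values of $\tau$ are bounded away from $0$. Moreover, on elements with $\nu=1$ the function $\tau$ takes only $O((\log R)^s)$ values below $R$, where $s$ is the number of primes dividing $N$.

Let $\hat A$ be generated by all $m$-th roots of non-trivial elements of $A$, for $m$ prime to $N$. By uniqueness, such a root of $a$ commutes with everything that commutes with $a$. Applying this twice shows that $\hat A$ is abelian. Each of its elements has an $m$-th power in $A$ with $m$ prime to $N$. So $\hat A$ is torsion-free and embeds in $A\otimes\BR$. It contains the $\nu(g)$-th root of each of its elements $g\ne1$. On commuting elements $\tau$ is homogeneous and subadditive, so it extends to a seminorm on $A\otimes\BR$.

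Assume that this seminorm is non-zero. We find $a,b\in\hat A$ with $\tau(a)>0$ and $\nu(a^nb)=1$ for all $n$. If $\tau$ is positive on $\hat A\setminus\{1\}$, then $\hat A$ is discrete in $A\otimes \BR$, and any basis $a,b$ will do. Otherwise there is $b\neq1$ in $\hat A$ with $\tau(b)=0$ and $\nu(b)=1$. Then $\tau=|\lambda|$ for a linear form $\lambda$, and $\lambda(\hat A)$ is discrete. Choose $a$ such that $\lambda(a)$ generates it. Suppose that $a^nb=h^p$ with $h\in\hat A$ and $p$ a prime not dividing $N$. Then $p$ divides $n$ and $b=(ha^{-n/p})^p$, contrary to $\nu(b)=1$.

Since $|\tau(a^nb)-n\tau(a)|\leq\tau(b)$ for $n\geq0$, the number of values $\tau(a^nb)$ below $R$ grows linearly in $R$. This contradicts the first paragraph.
\end{proof}

\begin{cor}\label{classes}
A group $G$ has no model for $\uueg$ with finite $1$-skeleton, and hence satisfies Conjecture A, in each of the following cases:
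\begin{enumerate}
\item[(a)] $G$ contains a copy of $\BZ^2$ with a non-trivial element that is undistorted in some finitely generated group containing $G$;
\item[(b)] $G$ contains $\BZ^2$ and embeds in a semihyperbolic group;
\item[(c)] some homomorphism $G\to\BR$ is non-zero on a copy of $\BZ^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Use the action on a Cayley graph in (a) and the action on $\BR$ in (c). Elements of infinite order in semihyperbolic groups are undistorted \cite[III.$\Gamma$.4]{BH}, so (b) follows from (a).
\end{proof}

\section{Length functions on HNN extensions}\label{sec:length}

In this section we study length functions for which cyclic subgroups are bounded. We extend them to HNN extensions and show that injectivity on large balls survives this process.

\begin{defn}
A \textbf{length} on a group $B$ is a function $\ell\colon B\to[0,\infty]$ such that $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$, $\ell(gh)\leq\ell(g)+\ell(h)$ and
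\[
\ell(g^n)\leq3\ell(g)\quad\text{for all }n\in\BZ.
\]
\end{defn}

A supremum of lengths is a length, so there is a largest length satisfying any given upper bounds. If $\ell$ is a length and $W>0$, then $\min(\ell,W)$ is a length.

An \textbf{extension} of $B$ will mean an HNN extension $H$ with any set $E$ of stable letters. For $e\in E^{\pm1}$ we denote the associated subgroup by $A_e$, so that $e^{-1}A_ee=A_{e^{-1}}$. By Britton's Lemma \cite[IV.2]{LS}, an element with reduced form $b_0e_1b_1\cdots e_nb_n$ determines the letters $e_j$ and the double cosets $A_{e_j^{-1}}b_jA_{e_{j+1}}$, where the missing subgroups at the two ends are trivial.

\begin{defn}
A \textbf{frame} for $H$ is a $B$-graph $Z$ with invariant positive edge lengths and the following structure.
\begin{enumerate}
\item[(a)] The vertex set contains $B$, acted on by left translation. Each vertex $z$ has a shortest path to $B$, whose length $\delta(z)$ we call its depth.
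\item[(b)] The other vertices are partitioned into \textbf{cells}, which $B$ permutes. No edge joins different cells. An element preserving a cell fixes it pointwise.
\item[(c)] For each $e\in E^{\pm1}$, a vertex $z_e$ with stabilizer $A_e$ is given.
\end{enumerate}
A length $\ell$ on $B$ \textbf{fits} $Z$ if every edge path between $b,b'\in B$ has length at least $2\ell(b^{-1}b')$.
\end{defn}

Suppose that $\ell$ fits $Z$. Allow paths to jump from any $b\in B$ to any $b'\in B$ at cost $\ell(b^{-1}b')$, and let $d$ be the resulting pseudometric. Note that $d(b,b')=\ell(b^{-1}b')$. For a cell $C$, let $\delta_C$ equal $\delta$ on $C$ and $0$ elsewhere. Put
\[
d^*(z,z')=\max\Big(d(z,z'),\ \sup_C|\delta_C(z)^2-\delta_C(z')^2|\Big).
\]
The \textbf{terms} of a reduced word $g=b_0e_1\cdots e_nb_n$ are the numbers
\[
d^*(z_{e_j^{-1}},\,b_jz_{e_{j+1}}),\qquad 0\leq j\leq n,
\]
where the two missing vertices are taken to be $1\in B$. They depend only on $g$. We let $\ell^H(g)$ be the largest term.

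\begin{lem}\label{extend}
The function $\ell^H$ is a length on $H$ extending $\ell$. Moreover, if $b\in B$ moves a vertex $z$ and $d(z,bz)<r$, then some conjugate of $b$ in $B$ has length less than $r$.
\end{lem}

\begin{proof}
Suppose that $bz\neq z$. Any path from $z$ to $bz$ meets $B$, say first in $p$ and last in $bp'$. Let $h,m,h'$ be the lengths of its three parts. Translating the last part by $b^{-1}$ gives an edge path from $p$ to $p'$ through $z$, so $\ell(p^{-1}p')\leq(h+h')/2$. Hence both $p^{-1}bp$ and $p'^{-1}bp'$ have length at most $m+(h+h')/2$. This proves the second claim. It also gives
\[
d(z,b^kz)\leq2\min(h,h')+3m+\tfrac32(h+h')\leq3(h+m+h').
\]
The supremum in the definition of $d^*(z,bz)$ equals $\delta(z)^2$, and for $b^k$ it is no larger. Thus for all $b$, $z$ and $k$,
\begin{equation}\label{tame}
d^*(z,b^kz)\leq3d^*(z,bz).
\end{equation}

Clearly $\ell^H$ is symmetric and extends $\ell$. When a product of two reduced words is reduced, just one new coefficient appears. It has the form $bab'$, where $b$ and $b'$ are coefficients of the factors and $a$ fixes the vertex common to their two terms. The new term is at most the sum of these two terms. So $\ell^H$ is subadditive.

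Let $g$ have $n>0$ stable letters and let $k\geq2$. If fewer than $n/2$ pairs cancel in $g\cdot g$, then every term of $g^k$ is a term of $g$ or of $g^2$, and $\ell^H(g^k)\leq2\ell^H(g)$. Otherwise $n$ is even, since the middle letter cannot cancel against itself. Then $g=xbx'$, where $b$ is the middle coefficient, its term is $d^*(z_e,bz_e)$ for some $e$, and $x'x=a\in A_e$. We have $g^k=x(ba)^ka^{-1}x'$. If this word is reduced, \eqref{tame} bounds its middle term by $3\ell^H(g)$. If not, reducing it creates one new term, bounded as above by the sum of two terms of $g$.
\end{proof}

\begin{ex}\label{frames}
We use three kinds of frames.

(a) \emph{Free products.} For $H=B*F$ with $F$ free on $E$, take $Z=B$ and $z_e=1$. We write $\|\cdot\|_\ell$ for $\ell^H$. It is the largest length of a coefficient.

(b) \emph{Cones.} Given radii $D_e=D_{e^{-1}}\geq1$, add for each $e$ the cosets $bA_e$ as one-point cells. Join each coset to its elements by edges of length $D_e$, and put $z_e=A_e$. If $\ell\leq D_e$ on $A_e$ for all $e$, then $\ell$ fits and $\ell^H(e)\leq D_e^2$.

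(c) \emph{Graphs.} Take a family of finite connected graphs $\Gamma$ with edge lengths, each with some boundary vertices labelled by elements of $B$. Label each other vertex $v$ by a new letter $v$, and let $H$ be the free product of $B$ with the free group on these letters. Attach $B\times\Gamma$ to $B$ by identifying $(b,v)$ with $b\cdot\mathrm{label}(v)$ for boundary vertices $v$. The cells are the interiors of the graphs $\{b\}\times\Gamma$. Put $z_v=(1,v)$ and $z_{v^{-1}}=1$. An edge from $v$ to $v'$ determines the \textbf{edge element} $\mathrm{label}(v)^{-1}\mathrm{label}(v')$, whose length is $d^*((1,v),(1,v'))$.
\end{ex}

Now let $H$ and $H'$ be framed extensions of $B$ and $B'$ with the same stable letters. A \textbf{morphism} is a homomorphism $f\colon H\to H'$ fixing the stable letters, taking $B$ into $B'$ and each $A_e$ isomorphically onto $A'_e$, together with an equivariant map of frames extending $f|_B$. This map has to preserve edge lengths, depths and the vertices $z_e$, and to take cells into cells.

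\begin{defn}
Let $\ell,\ell'$ be lengths on $B,B'$ and let $F$ be a free group with a given basis, possibly empty. A homomorphism $f\colon B*F\to B'$ is \textbf{$(r,\varepsilon)$-faithful} for $(\ell,\ell')$ if every $\omega\neq1$ with $\|\omega\|_\ell<r$ satisfies $f(\omega)\neq1$ and $\ell'(f(\omega))\leq\|\omega\|_\ell+\varepsilon$.
\end{defn}

The squared depths were put into $d^*$ to make the error in the next lemma sublinear in $r$.

\begin{lem}\label{transfer}
Let $f\colon H\to H'$ be a morphism, and let $\ell,\ell'$ fit the frames. Extend $f$ to $H*F$ by a homomorphism $F\to B'$. If $B*F\to B'$ is $(r,\varepsilon)$-faithful for $(\ell,\ell')$, then $H*F\to H'$ is $(r-\sqrt r,\varepsilon+3\sqrt r)$-faithful for $(\ell^H,\ell'^{H'})$.
\end{lem}

\begin{proof}
Let $\omega\in H*F$ have norm $x<r-\sqrt r$. Write it as a reduced word $\omega_0e_1\omega_1\cdots e_n\omega_n$ with $\omega_j\in B*F$. We may assume $n\geq1$. It suffices to show that $f(\omega_0)e_1\cdots e_nf(\omega_n)$ is reduced and that its terms are at most $x+\varepsilon+3\sqrt r$. Fix $j$ and put $z=z_{e_j^{-1}}$ and $z'=z_{e_{j+1}}$. A cancellation at position $j$ would give $z=z'$ and $f(\omega_ja)=1$ for some $a$ fixing $z$, although $\omega_j$ is not in the stabilizer of $z$.

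Suppose first that $\omega_j=b\in B$, so $d^*(z,bz')\leq x$. The distance $d(z,bz')$ can be computed using paths with at most one jump. Hence $f$ increases it by at most $\varepsilon$. The supremum over cells does not increase. In case of a cancellation, Lemma \ref{extend} gives a conjugate of $ba\neq1$ of length less than $r$ in the kernel of $f$, which is impossible.

Now suppose that $\omega_j\notin B$. Let $b$ and $b'$ be its first and last coefficients. Then $d^*(z,b)\leq x$ and $d^*(1,b'z')\leq x$, so $z$ and $z'$ have depth at most $\sqrt r$. Let $p,p'\in B$ be nearest to $z,z'$. Then
\[
\|p^{-1}\omega_jp'\|_\ell\leq x+\sqrt r<r .
\]
So the distance from $f(z)$ to $f(\omega_j)f(z')$ is at most $x+\varepsilon+3\sqrt r$. The supremum over cells is at most $\max(\delta(z),\delta(z'))^2\leq x$. In case of a cancellation, the displayed estimate also holds for the non-trivial element $p^{-1}\omega_jap$ of the kernel. This is again impossible.
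\end{proof}

We also need to push lengths forward.

\begin{lem}\label{closure}
Let $f\colon L\to V$ be a homomorphism, $\|\cdot\|$ a length on $L$, and $W>0$. Let $\ell$ be the largest length on $V$ with $\ell(f(\omega))\leq\|\omega\|$ whenever $\|\omega\|<W$.
\begin{enumerate}
\item[(a)] If $\ell(g)<W$, then $g=f(\omega)$ for some $\omega$ with $\|\omega\|<W$.
\item[(b)] Let $\kappa>0$ and $C\geq0$. If a length $\mu$ on $V$ satisfies $\mu(f(\omega))\leq\kappa\|\omega\|+C$ whenever $\|\omega\|<W$, then $\mu\leq(\kappa+6C/W)\ell+C$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $\omega\in L$ an atom if $\|\omega\|<W$, and give it weight $\|\omega\|$. Consider expressions built from atoms by products and powers. Weights add in a product, and taking a power triples the weight. Then $\ell(g)$ is the infimum of the weights of expressions for $g$. An expression of weight less than $W$ evaluates in $L$ to an atom of no greater weight. This proves (a).

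For (b), we may therefore use only expressions in which every power has weight at least $W$, any two adjacent atoms in a product have total weight at least $W$, and no factor of a product is a product. Let $w$ be the weight of such an expression. Let $n$ be its number of atoms, where an atom inside $j$ powers counts $3^j$ times. Then $\mu(g)\leq\kappa w+Cn$. If $w<W/3$, then $n=1$. We show by induction that $n\leq6w/W-1$ if $w\geq W/3$.

This is clear for an atom. For a power, the induction hypothesis gives the stronger bound $n\leq6w/W-3$. A run of adjacent atoms of total weight $w'$ has at most $2w'/W+1$ members. So a product with $q\geq1$ powers among its factors has $n\leq6w/W-3q+(q+1)$. Finally, a product of two or more atoms has $w\geq W$ and $n\leq2w/W+1$. The claim follows in every case.
\end{proof}

\section{An embedding construction}\label{sec:emb}

In this section we fix a finite alphabet $\Sigma$ and embed suitable quotients $V$ of the free group $F(\Sigma)$ into new quotients $T(V)$. The group $T(V)$ arises from $V$ by six framed extensions. We begin with the machine that is built into it.

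A \textbf{rule} is a bijection $\rho\colon dk+c\mapsto d'k+c'$ $(k\in\BZ)$ between two residue classes, together with a vector $\epsilon(\rho)\in\BZ^3$.

\begin{lem}\label{machine}
There are finite sets of rules $\mathcal I_m$ $(m\in\BZ/6)$ and a computable map $v=(v_1,v_2,v_3)\colon\BZ\to\BN^3$ with the following property. From an index of a recursively enumerable set $\mathcal T\subseteq\BN^3$, one can compute decision procedures for sets $\Omega_m\subseteq\BZ$, and elements $n_m\in\Omega_m$, such that:
\begin{enumerate}
\item[(a)] all intersections $\Omega_m\cap\Omega_{m'}$ with $m\neq m'$ are equal to one set $\Omega$, which $v$ maps bijectively onto $\mathcal T$;
\item[(b)] for $n$ in the domain of $\rho\in\mathcal I_m$, we have $n\in\Omega_m$ if and only if $\rho(n)\in\Omega_m$, and then $v(\rho(n))=v(n)+\epsilon(\rho)$;
\item[(c)] the rules in $\mathcal I_m$ have disjoint domains not containing $n_m$, and repeated application of them takes every element of $\Omega_m$ to $n_m$.
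\end{enumerate}
\end{lem}

\begin{proof}
Take a deterministic universal register machine \cite{Mi} whose input is an index and a triple, and which halts exactly if the triple lies in the set with that index. Arrange that on halting the index register has its initial value and all other registers are zero. Add a new start state, never revisited, from which the machine first checks that its work registers are zero. Add a clock register, which is decremented before each original instruction. If a check or a decrement of the clock fails, the machine enters a dead state. The new machine stops from every configuration. Take six copies of it that share the registers and the start state, but no other state.

Number the states $0,\dots,M-1$. Encode a configuration with state $s$ and register contents $r_j$ as $Mg+s$, where $g=\prod p_j^{r_j}$ for distinct primes $p_j$. Let $v$ read off the registers of the triple, and let it be zero on integers that are not codes. An increment becomes a rule $Mk+s\mapsto Mpk+s'$. A conditional decrement becomes the rules $Mpk+s\mapsto Mk+s'$ and $M(pk+j)+s\mapsto M(pk+j)+s''$ for $0<j<p$. Let $\epsilon$ record the change in the triple.

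Let $n_m$ encode the halting state of the $m$-th copy, with the given index in its register and zero in all others. Let $\Omega_m$ be the set of integers that the rules of this copy take to $n_m$. It consists of codes of configurations, so it is decidable. A start configuration lies in $\Omega_m$ exactly if it has the given index, empty work registers, a triple from $\mathcal T$, and the exact running time on the clock. This gives (a), while (b) and (c) hold by construction.
\end{proof}

\subsection*{Alphabets and constants}
We use eight \textbf{families} $f\in\{a,b,r^1,\dots,r^6\}$. Let $\Sigma$ consist of two letters $f_0,\beta_f$ for each family and one letter $\theta_\rho$ for each rule of each $\mathcal I_m$. For $n\in\BZ$ we have the words
\[
f_n=\beta_f^nf_0\beta_f^{-n},\qquad q_n=a_nb_n^{-1}.
\]
Fix a computable list $(u_i,k_i)_{i\geq1}$ of all pairs with $u_i\in F(\Sigma)$ and $k_i\geq1$. Put $K=576^2$, $W_0=4K$ and $C_0=0$. Recursively, let $W_i$ be the least square greater than $W_{i-1}$ such that
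\begin{equation}\label{constants}
C_i:=C_{i-1}+2K|u_i|+18\sqrt{W_i}\ \leq\ 2^{-i}W_i/24 .
\end{equation}
Take new letters $Y_i=\{y_{i,0},\dots,y_{i,k_i-1}\}$ and let $Y=\bigcup_iY_i$. Set $D(s)=W_0$ for $s\in\Sigma$ and $D(y)=W_i$ for $y\in Y_i$.

Divide the even positive integers computably into blocks, one of size $2D(g)^2$ for each $g\in\Sigma\cup Y$. Let $\sigma(g)$ be the product, in increasing order, of the words $q_n$ over the block of $g$. This defines a homomorphism $\sigma\colon F(\Sigma\cup Y)\to F(\Sigma)$. In every quotient of $F(\Sigma)$ we define elements $y_{i,j}$ by
\begin{equation}\label{ydef}
y_{i,j}=\sigma(y_{i,j-1})\quad(0<j<k_i),\qquad y_{i,0}=\sigma(y_{i,k_i-1})\,u_i^{-1}.
\end{equation}
Here $\sigma$ is applied to letters, so the right-hand sides are explicit words in $\Sigma$.

Now fix an index of a recursively enumerable set $J\subseteq F(\Sigma)$. Nothing above depends on it. A quotient $V$ of $F(\Sigma)$ is \textbf{good} if it is torsion-free and if $b_0$ and all words in $J$ are non-trivial in $V$. A length $\ell$ is \textbf{admissible} if $\ell(g)\leq D(g)$ for all $g\in\Sigma\cup Y$.

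\subsection*{The six extensions}
Let $V$ be good. We carry an admissible length along the following steps by Lemma \ref{extend}. The frames do not depend on this length.

\smallskip\noindent\textbf{Step 1.} If the enumeration of $J$ outputs a word $w_j$ at time $j$, adjoin a stable letter $x_j$ with
\begin{equation}\label{xrel}
x_j^{-1}w_jx_j=b_0 .
\end{equation}
The set of such $j$ is decidable. Use cones of radius $3W_0(|w_j|+1)$, and let $D(x_j)$ be the square of this radius. The length fits, and $x_j$ gets length at most $D(x_j)$.

\smallskip\noindent\textbf{Step 2.} For each $g\in\Sigma\cup Y\cup\{x_j\}$, take an oriented path with $2D(g)^2$ edges whose ends are labelled $1$ and $g$. The height of a vertex is the number of edges to the nearer end. An edge between heights $h$ and $h+1$ gets length $\sqrt{h+1}-\sqrt h$. Apply Example \ref{frames}(c). The path has total length $2D(g)$, so the length fits. A vertex of height $h$ has depth $\sqrt h$, so all edge elements have length at most $1$.

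\smallskip\noindent\textbf{Step 3.} Regard each relation \eqref{ydef} and \eqref{xrel} as a relator in $\Sigma\cup Y\cup\{x_j\}$, and rewrite it in the edge elements of Step 2. If it has $p$ letters, take the square grid on $\BZ/p\times\{0,\dots,p^2-1\}$. Cut each square by a diagonal, and cone off the top circle to an apex of height $p^2$. Label the bottom circle by the prefixes of the relator. Vertical edges from height $h$ to $h+1$, including those to the apex, get length $\sqrt{h+1}-\sqrt h$. All other edges get length $2$.

Apply Example \ref{frames}(c) to these discs. A path between boundary vertices through the apex has length at least $2p$. One that avoids the apex has length at least twice the number of boundary edges separating its ends. So the length fits. Again depth is the square root of height, so all edge elements have length at most $2$.

Name the edge elements of Steps 2 and 3 as $q_n$. For the path of $g\in\Sigma\cup Y$ use the block of $g$. For the remaining edges use, computably, a decidable set of odd positive integers. Boundary edges of discs keep their names and orientations from Step 2. Orient the other edges away from the boundary and according to an ordering of the interior vertices. Each triangle then gives a relation $q_{n'}q_{n''}=q_{n'''}$. Let $\mathcal T$ be the set of these triples, and apply Lemma \ref{machine} to it. As part of this step, adjoin a free letter $q_n$ with $z_{q_n^{\pm1}}=1$ for each unused $n\in\BZ$. Call the resulting group $P$.

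\smallskip\noindent\textbf{Step 4.} Adjoin free letters $b_n$ $(n\in\BZ)$ and put $a_n=q_nb_n$. Writing $v_j$ for $v_j(n)$, set
\[
(\zeta_1(n),\dots,\zeta_6(n))=(a_{v_1},\,b_{v_1}^{-1},\,a_{v_2},\,b_{v_2}^{-1},\,b_{v_3},\,a_{v_3}^{-1}).
\]
Adjoin elements $r^m_n$ $(m\in\BZ/6,\ n\in\BZ)$ subject to
\begin{equation}\label{spokes}
r^m_n=\zeta_m(n)\,r^{m+1}_n\qquad(n\in\Omega_m).
\end{equation}
For fixed $n$, either none, one or all six of these relations are present. In the last case $v(n)\in\mathcal T$, so $\zeta_1(n)\cdots\zeta_6(n)=1$ and one relation is redundant. Hence the new group $P'$ is the free product of $P$ with a free group. A basis consists of the $b_n$ and one chosen element from each class of elements $r^m_n$ linked by \eqref{spokes}. Use Example \ref{frames}(a).

Let $f(m)\in\{a,b\}$ be the family occurring in $\zeta_m$. Let $L_m\leq P'$ be generated by the families $f(m)$, $r^m$ and $r^{m+1}$.

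\begin{lem}\label{Lm}
The elements $f(m)_n$ and $r^m_n$ $(n\in\BZ)$ and $r^{m+1}_n$ $(n\notin\Omega_m)$ form a basis of $L_m$. It extends computably to a basis of a free complement of $P$ in $P'$. The same holds with $r^m$ and $r^{m+1}$ exchanged. Every element of $L_m$ has length at most $24$.
\end{lem}

\begin{proof}
Replacing all $b_n$ by $a_n$ is a change of basis over $P$. Each listed $r$-element has the form $wr$, where $w$ is a product of at most five elements $\zeta_j(n)^{\pm1}$ and $r$ is a chosen generator. Different listed elements have different $r$. This proves the claims about bases.

A reduced word in the $a_n$, or in the $b_n$, has length at most $4$, since each coefficient is a product of at most two elements $q_n^{\pm1}$. Each $w$ has length at most $10$. In a reduced word in the basis of $L_m$ the letters $r$ do not cancel. They cut the word into pieces of length at most $10+4+10$.
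\end{proof}

\noindent\textbf{Step 5.} Each family freely generates a subgroup of some $L_m$. Adjoin stable letters $\beta_f$ with $\beta_ff_n\beta_f^{-1}=f_{n+1}$, using cones of radius $24$. Call the result $R$. For $d\geq1$ put
\[
R(m,c,d)=\big\langle f(m)_0,\ \beta_{f(m)},\ r^m_c,\ \beta_{r^m}^d,\ r^{m+1}_c,\ \beta_{r^{m+1}}^d\big\rangle\leq R .
\]

\begin{lem}\label{Rm}
The relations \eqref{spokes} for $n\in\Omega_m\cap(c+d\BZ)$, written in these six generators, give an aspherical presentation of $R(m,c,d)$. Its elements have length at most $576$. Membership in it is decidable, given a solution of the word problem in $P$.
\end{lem}

\begin{proof}
Let $L$ be generated by the family $f(m)$ and by the $r^m_n,r^{m+1}_n$ with $n\equiv c\pmod d$. Let $A$ be the subgroup generated by one of these three families. By Lemma \ref{Lm}, $L$ and $A$ are generated by subsets of a common basis. So $L\cap A$ is generated by the members of that family just listed. By Britton's Lemma, $R(m,c,d)$ is the HNN extension of $L$ with stable letters $\beta_{f(m)},\beta^d_{r^m},\beta^d_{r^{m+1}}$, and its reduced words remain reduced in $R$.

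In the presentation of $L$ by \eqref{spokes}, every $2$-cell has a free edge. The associated subgroups are free. Hence the resulting presentation of the HNN extension is aspherical, and eliminating the redundant generators gives the first claim. The terms of a reduced word with coefficients in $L$ are at most $\max(3\cdot24,24^2)=576$.

Membership in $L$ and in $LA$ can be read off from normal forms in the free product $P'$. Let $g=g_0\beta^{\pm1}\cdots$ be reduced. If $g\in R(m,c,d)$, then $\beta$ belongs to one of the three families, and $g_0\in lA$ for some $l\in L$, where $A$ is generated by that family. For any such $l$, the element $\beta^{\mp d}l^{-1}g$ then has fewer stable letters than $g$; here $d$ is replaced by $1$ for the family $f(m)$. So we test these conditions and continue with the shorter element.
\end{proof}

\noindent\textbf{Step 6.} Let $\rho\colon dk+c\mapsto d'k+c'$ be a rule in $\mathcal I_m$. Let $\epsilon$ be the coordinate of $\epsilon(\rho)$ corresponding to the $v_j$ in $\zeta_m$. By Lemmas \ref{machine}(b) and \ref{Rm}, the assignment
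\[
f(m)_0\mapsto f(m)_\epsilon,\quad\beta_{f(m)}\mapsto\beta_{f(m)},\quad r_c\mapsto r_{c'},\quad\beta_r^d\mapsto\beta_r^{d'}\qquad(r=r^m,r^{m+1})
\]
defines an isomorphism $R(m,c,d)\to R(m,c',d')$. It takes the relation indexed by $n$ to the one indexed by $\rho(n)$. Adjoin a stable letter $\theta_\rho$ inducing it, using cones of radius $576$.

\smallskip
The resulting group is $T(V)$. We write $\varphi\colon V\to T(V)$ for the inclusion, and $\ell^+$ for the length on $T(V)$ obtained from an admissible length $\ell$. The elements $f_0,\beta_f,\theta_\rho$ introduced in Steps 4--6 generate $T(V)$, and we use \emph{these} to view it as a quotient of $F(\Sigma)$. Then
\begin{equation}\label{phisigma}
\varphi(g)=\sigma(g)\quad(g\in\Sigma\cup Y),\qquad\ell^+(s)\leq K\quad(s\in\Sigma).
\end{equation}
The group $T(V)$ is torsion-free, and the $b_n$ freely generate a subgroup of it.

Recall that the \textbf{power problem} asks whether $g\in\langle h\rangle$ for given $g$ and $h$. It includes the word problem.

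\begin{prop}\label{T}
Let $V$ be good.
\begin{enumerate}
\item[(a)] There is a finite set $\mathcal R\subseteq F(\Sigma)$, independent of $V$, such that if $\langle\Sigma\mid\mathcal S\rangle$ is an aspherical presentation of $V$, then $\langle\Sigma\mid\mathcal R,\sigma(\mathcal S)\rangle$ is an aspherical presentation of $T(V)$.
\item[(b)] From the index of $J$ and any program one can compute a second program, which solves the power problem in $T(V)$ whenever the first solves it in $V$.
\item[(c)] Let $V'$ be a good quotient of $V$. Then $T(V')$ is a quotient of $T(V)$. Suppose that $f\colon V*F\to V'$ extends the quotient map and is $(r,0)$-faithful for admissible lengths $(\ell,\ell')$, where $r\geq W_0$. Then the map $T(V)*F\to T(V')$ given by the quotient map and by $\varphi\circ f|_F$ is $(r-6\sqrt r,18\sqrt r)$-faithful for $(\ell^+,\ell'^+)$.
\end{enumerate}
\end{prop}

\begin{proof}
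(a) We use repeatedly that a graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical. Thus the presentation on $\Sigma\cup Y\cup\{x_j\}$ with relations $\mathcal S$, \eqref{ydef} and \eqref{xrel} is aspherical. Subdivide its complex as in Steps 2 and 3. Then split each edge $q_n$ as $a_nb_n^{-1}$, and split the triangle $v(n)$, for $n\in\Omega$, into six triangles by spokes $r^1_n,\dots,r^6_n$. Identify all vertices, which up to homotopy only wedges on circles. The remaining generators and relations of $P'$ contribute circles and $2$-cells with a free edge. So $P'$ has an aspherical presentation with generators $f_n$ and relations \eqref{spokes} and $\sigma(\mathcal S)$. Perform Step 5 and eliminate the $f_n$ with $n\neq0$. This gives an aspherical presentation of $R$ on the letters $f_0,\beta_f$, with the same relations.

For each rule, attach the product of $[0,1]$ with the presentation complex of Lemma \ref{Rm}. We obtain a $3$-dimensional $K(T(V),1)$, say $X$. Let $\mathcal R$ consist of the six relations for each $\theta_\rho$ and the six relations \eqref{spokes} with $n=n_m$. Let $X'\subseteq X$ be the complex of $\langle\Sigma\mid\mathcal R,\sigma(\mathcal S)\rangle$. By Lemma \ref{machine}(c), the other relations \eqref{spokes} follow from $\mathcal R$ by conjugating with letters $\theta_\rho$. So $\pi_1X'=\pi_1X$.

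The $2$-cells and the $3$-cells outside $X'$ are both indexed by the pairs $(m,n)$ with $n\in\Omega_m\setminus\{n_m\}$. In the relative chain complex of the universal covers, the boundary of the $3$-cell $(m,n)$ is the difference of translates of the $2$-cells $(m,n)$ and $(m,\rho(n))$. Order the pairs by the number of steps from $n$ to $n_m$. The boundary map is then triangular with units on the diagonal, hence bijective. By Whitehead's theorem, $X'\simeq X$.

(b) Consider an extension of a group with solvable power problem, in which membership in the associated subgroups is uniformly decidable and the associated isomorphisms are computable. There we can compute reduced and cyclically reduced forms. To decide whether $g\in\langle h\rangle$, conjugate so that $h$ is cyclically reduced. If $h$ contains a stable letter, counting stable letters bounds the exponent. Otherwise the question reduces to the base group.

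This applies to all six steps. Membership is decided by the power problem of $V$ in Step 1, trivially in Steps 2--4, by Lemma \ref{Lm} in Step 5 and by Lemma \ref{Rm} in Step 6. The isomorphisms are given on generators, so they can be computed by searching for an expression in those generators. All the data are computable from the index of $J$.

(c) At each step, the associated subgroups for $V$ and for $V'$ have the same presentations, and the frames are built from the same radii and graphs. So the quotient map induces a morphism at each step. Now apply Lemma \ref{transfer} six times.
\end{proof}

We need one degenerate case of the construction.

\begin{lem}\label{bottom}
For $V=V'=F(\Sigma\cup Y)$, formula \eqref{phisigma} and Proposition \ref{T}(c) hold with $F(\Sigma)$ in place of $T(V)$ and with $\varphi=\sigma$.
\end{lem}

\begin{proof}
Omit Step 1, the discs of Step 3 and the relations \eqref{spokes}, and adjoin the $\theta_\rho$ as free letters. Then $P$ is free on the $q_n$, the group $P'$ is free on the $f_n$, and the final group is free on $\Sigma$. The estimates are unchanged.
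\end{proof}

\section{Iterating the embedding}\label{sec:tower}

In this section we iterate $T$. We show that a word which survives an explicit number of iterations survives all of them.

Put $V_0=F(\Sigma\cup Y)$ and $V_1=F(\Sigma)$. For $n\geq1$, define $V_{n+1}=T(V_n)$ provided that $V_n$ is defined and good. For now the tower may be finite, and all statements concern only those $V_n$ that are defined. We have embeddings $\varphi\colon V_n\to V_{n+1}$ for $n\geq0$. By induction and Proposition \ref{T}(c), we also have quotient maps $\pi_n\colon V_n\to V_{n+1}$ for $n\geq1$, which are the identity on $\Sigma$. By \eqref{ydef} and \eqref{phisigma}, the following holds in $V_{n+1}$:
\begin{equation}\label{yrec}
y_{i,j}=\varphi(y_{i,j-1})\quad(0<j<k_i),\qquad y_{i,0}=\varphi(y_{i,k_i-1})\,u_i^{-1}.
\end{equation}

Since $K=W_0/4$, words in $\Sigma$ become shorter when we descend one level. The elements $y_{i,j}$ do not, because they reappear in \eqref{yrec}. We therefore give them length zero, one set $Y_i$ at a time.

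On each $V_n$, let $\ell_0$ be the largest length with $\ell_0\leq W_0$ on $\Sigma$. It is at least $W_0$ on non-trivial elements. For $i\geq1$, let $\ev_i\colon V_n*F(Y_i)\to V_n$ be the identity on $V_n$ and send each letter to the element of the same name. Let $\ell_i$ be the largest length on $V_n$ such that
\[
\ell_i(\ev_i(\omega))\leq\|\omega\|_{\ell_{i-1}}\quad\text{whenever }\|\omega\|_{\ell_{i-1}}<W_i .
\]
Then $\ell_i\leq W_0$ on $\Sigma$ and $\ell_i=0$ on $Y_1\cup\dots\cup Y_i$. Hence $\lambda_i=\min(\ell_i,W_{i+1})$ is admissible. Put $\kappa_0=1/4$ and $\kappa_i=\kappa_{i-1}+6C_i/W_i$. By \eqref{constants}, we have $\kappa_i\leq1/2$.

\begin{prop}\label{contract}
The following hold for all $n\geq 0$.
\begin{enumerate}
\item[(a)] For $i\geq1$, no $\omega\neq1$ in $V_n*F(Y_i)$ with $\|\omega\|_{\ell_{i-1}}<W_i$ lies in the kernel of $\ev_i$.
\item[(b)] For $i\geq0$, the length $\lambda_i^+$ on $V_{n+1}$, obtained from $\lambda_i$ on $V_n$, satisfies $\lambda_i^+\leq\kappa_i\ell_i+C_i$.
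\end{enumerate}
\end{prop}

\begin{proof}
For $i=0$, part (b) follows from \eqref{phisigma} and the maximality of $\ell_0$. Let $i\geq1$ and assume (b) for $i-1$. We use induction on $n$. On $V_0$, the length $\ell_{i-1}$ is infinite outside the subgroup generated by $\Sigma,Y_1,\dots,Y_{i-1}$. So (a) holds for $n=0$.

Assume (a) for $V_n$. Then $\ev_i$ is $(W_i,0)$-faithful for $(\lambda_{i-1},\lambda_i)$. Let $f\colon V_{n+1}*F(Y_i)\to V_{n+1}$ be the identity on $V_{n+1}$ and send each letter $y$ to $\varphi(y)$. By Proposition \ref{T}(c) or Lemma \ref{bottom}, the map $f$ is $(W_i-6\sqrt{W_i},18\sqrt{W_i})$-faithful for $(\lambda_{i-1}^+,\lambda_i^+)$.

Let $\alpha$ be the automorphism of $V_{n+1}*F(Y_i)$ that fixes $V_{n+1}$ and is given by
\[
y_{i,j}\mapsto y_{i,j-1}\quad(j>0),\qquad y_{i,0}\mapsto y_{i,k_i-1}u_i^{-1}.
\]
By \eqref{yrec}, we have $\ev_i=f\circ\alpha$ at level $n+1$. The map $\alpha$ takes reduced words to reduced words, and multiplies each coefficient on either side by $1$ or $u_i^{\pm1}$. Let $\omega\neq1$ satisfy $x=\|\omega\|_{\ell_{i-1}}<W_i$. By (b) for $i-1$ and \eqref{constants},
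\[
\|\alpha(\omega)\|_{\lambda_{i-1}^+}\leq\kappa_{i-1}x+C_{i-1}+2K|u_i|<W_i-6\sqrt{W_i}.
\]
Therefore $\ev_i(\omega)\neq1$, which is (a) for $V_{n+1}$. Moreover, $\lambda_i^+(\ev_i(\omega))\leq\kappa_{i-1}x+C_i$. Lemma \ref{closure}(b) now gives (b).
\end{proof}

\begin{prop}\label{stable}
Let $w\in F(\Sigma)$ and $n\geq W_0|w|$. If $w\neq1$ in $V_n$, then $w\neq1$ in $V_{n+1}$.
\end{prop}

\begin{proof}
Put $R_n=W_0+n-1$. We prove the following by induction on $n\geq1$.
\begin{itemize}
\item[$(*)$] For every $i$ with $W_i\leq R_n$, the map $\pi_n$ kills no $g\neq1$ with $\ell_i(g)<\min(R_n,W_{i+1})$.
\end{itemize}
This suffices: choose $i$ with $W_i\leq R_n\leq W_{i+1}$, and note that $\ell_i(w)\leq W_0|w|<R_n$.

For $n=1$ only $i=0$ occurs, and there is no such $g$. Assume $(*)$ for $n$. Let $W_i\leq R_n$ and put $r=\min(R_n,W_{i+1})$. Then $\pi_n$ is $(r,0)$-faithful for $(\lambda_i,0)$. By Proposition \ref{T}(c) with $F$ trivial, $\pi_{n+1}$ kills no $g\neq1$ with $\lambda_i^+(g)<r-6\sqrt r$. If $\ell_i(g)<r+1$, then Proposition \ref{contract}(b) gives
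\[
\lambda_i^+(g)<\frac{r+1}2+\frac r{24}<r-6\sqrt r .
\]
This proves $(*)$ for $n+1$ and these $i$.

It remains to treat the case $W_i=R_{n+1}$. For every $j<i$, we have just shown that $\pi_{n+1}$ kills no $g\neq1$ with $\ell_j(g)<W_{j+1}$. So it takes reduced words $\omega\in V_{n+1}*F(Y_{j+1})$ with $\|\omega\|_{\ell_j}<W_{j+1}$ to reduced words. It follows by induction on $j\leq i$ that $\pi_{n+1}$ does not increase $\ell_j$, since $\ell_j\circ\pi_{n+1}$ satisfies the bounds defining $\ell_j$. Now let $g\neq1$ and $\ell_i(g)<W_i$. By Lemma \ref{closure}(a), $g=\ev_i(\omega)$ with $\|\omega\|_{\ell_{i-1}}<W_i$. The image of $\omega$ in $V_{n+2}*F(Y_i)$ is non-trivial and still has norm less than $W_i$. Hence $\pi_{n+1}(g)\neq1$ by Proposition \ref{contract}(a).
\end{proof}

\section{A finitely presented group with BVC}\label{sec:main}

In this section we choose the set $J$ and pass to the limit of the tower. We use the recursion theorem in the following form \cite[\S11.2]{Ro}: for every total computable function $h$, there is an index $e$ such that $e$ and $h(e)$ enumerate the same set.

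\begin{prop}\label{fixed}
The index of $J$ can be chosen such that every $V_n$ with $n\geq1$ is defined and good, and $J$ is the set of words that are non-trivial in all of them.
\end{prop}

\begin{proof}
Start with any index $e$, and with a program $\mathcal A_1$ for the power problem in $F(\Sigma)$. By Proposition \ref{T}(b), we can compute from $e$ programs $\mathcal A_2,\mathcal A_3,\dots$ such that $\mathcal A_n$ solves the power problem in $V_n$ whenever $V_n$ is defined. Consider the set of non-empty reduced words $w$ for which each of $\mathcal A_1,\dots,\mathcal A_{W_0|w|}$ halts and declares $w$ non-trivial. This set is recursively enumerable, with an index $h(e)$ computable from $e$. By the recursion theorem, we can choose $e$ such that it equals $J$.

Suppose that $V_n$ is defined, so that $\mathcal A_1,\dots,\mathcal A_n$ are correct. Let $w\in J$. If $n\leq W_0|w|$, then $w\neq1$ in $V_n$ by the definition of $J$. Otherwise $w\neq1$ in $V_{W_0|w|}$, and Proposition \ref{stable} shows that $w\neq1$ in $V_n$. Also, $V_n$ is torsion-free and $b_0\neq1$ in it. Hence $V_n$ is good and $V_{n+1}$ is defined.

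By induction the tower is infinite, and the words of $J$ survive in all of it. Conversely, all $\mathcal A_n$ are now correct, so every word that survives lies in $J$.
\end{proof}

Fix such an index. Let $U$ be the direct limit of the groups $V_n$ along the maps $\pi_n$. It is torsion-free, and $J$ is the set of words that are non-trivial in $U$. The embeddings $\varphi$ are all induced by $\sigma$, so they induce an injective endomorphism $\varphi$ of $U$. Let
\[
G=\langle U,t\mid tut^{-1}=\varphi(u),\ u\in U\rangle,
\]
and define $\chi\colon G\to\BZ$ by $\chi(U)=0$ and $\chi(t)=1$.

\begin{thm}\label{main}
The group $G$ has the finite aspherical presentation
\begin{equation}\label{pres}
\langle\Sigma,t\mid\mathcal R,\ tst^{-1}=\sigma(s)\ (s\in\Sigma)\rangle .
\end{equation}
The kernel of $\chi$ contains a non-abelian free group. Two non-trivial elements of $G$ are conjugate if and only if they have the same image under $\chi$. In particular, $G$ has BVC and is not virtually cyclic.
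\end{thm}

\begin{proof}
By Proposition \ref{T}(a), $\langle\Sigma\mid\sigma^j(\mathcal R),\ 0\leq j\leq n-2\rangle$ is an aspherical presentation of $V_n$. Taking the union, $\langle\Sigma\mid\sigma^j(\mathcal R),\ j\geq0\rangle$ is an aspherical presentation of $U$. Realize $\varphi$ by the self-map of its complex that is $\sigma$ on the $1$-skeleton and takes the cell $\sigma^j(r)$ to the cell $\sigma^{j+1}(r)$, for $r\in\mathcal R$. Since $\varphi$ is injective, the mapping torus is a $K(G,1)$.

The complex of \eqref{pres} is a subcomplex with the same fundamental group. Relative to it, the $3$-cell over $\sigma^j(r)$ has as its boundary the difference of translates of $\sigma^{j+1}(r)$ and $\sigma^j(r)$. As in the proof of Proposition \ref{T}(a), the relative boundary map is bijective. So \eqref{pres} is aspherical.

The $b_n$ freely generate a subgroup at every level of the tower, and hence in $U\leq\ker\chi$.

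Every element of $G$ has the form $t^{-p}ut^q$ with $u\in U$. It is therefore conjugate to $ut^k$, where $k$ is its image under $\chi$. If $k=0$ and $u\neq1$, then $u$ is represented by a word in $J$. By \eqref{xrel}, $\varphi(u)$ is conjugate to $\varphi(b_0)$ in $U$, so $u$ is conjugate to $b_0$ in $G$. If $k\geq1$, choose $i$ with $(u_i,k_i)=(u,k)$ and put $y=y_{i,0}$. Then \eqref{yrec} gives $y=\varphi^k(y)u^{-1}$, and so
\[
y^{-1}t^ky=y^{-1}\varphi^k(y)\,t^k=ut^k .
\]
The case $k\leq-1$ follows by taking inverses.

Since $G$ is torsion-free, its virtually cyclic subgroups are cyclic. Each of them is thus conjugate into $\langle b_0\rangle$ or $\langle t\rangle$.
\end{proof}

\begin{cor}\label{notA}
The group $G$ has exponential growth and linear conjugacy growth. It admits a model for $\uueg$ with finite $0$-skeleton, but none with finite $1$-skeleton.
\end{cor}

\begin{proof}
The free subgroup gives exponential growth. For the generating set $\Sigma\cup\{t\}$, the ball of radius $n\geq1$ meets exactly $2n+2$ conjugacy classes. A finite $0$-skeleton exists by \cite[Lemma 1.3]{vPW1}. Finally, the proof of Theorem \ref{main} gives $h\in U$ with $h\varphi(b_0)h^{-1}=\varphi^2(b_0)$. Then $h^{-1}t$ and $\varphi(b_0)$ generate a copy of $\BZ^2$ on which $\chi$ is non-zero, and Corollary \ref{classes}(c) applies.
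\end{proof}

\begin{thebibliography}{BCEL}

\bibitem[AC]{AC} S.~Aanderaa and D.~E.~Cohen, \emph{Modular machines and the Higman--Clapham--Valiev embedding theorem}, in: Word Problems II, North-Holland, 1980.

\bibitem[BCEL]{BCEL} Y.~Barnea, R.~Camina, M.~Ershov and M.~L.~Lewis, \emph{On groups that can be covered by conjugates of finitely many cyclic or procyclic subgroups}, arXiv:2210.15746.

\bibitem[BH]{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Gr]{Gr} R.~I.~Grigorchuk, \emph{An example of a finitely presented amenable group not belonging to the class EG}, Sb. Math. \textbf{189} (1998).

\bibitem[GW]{GW} J.~R.~J.~Groves and J.~S.~Wilson, \emph{Soluble groups with a finiteness condition arising from Bredon cohomology}, Bull. Lond. Math. Soc. \textbf{45} (2013).

\bibitem[HNN]{HNN} G.~Higman, B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{24} (1949).

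\bibitem[JL]{JL} D.~Juan-Pineda and I.~J.~Leary, \emph{On classifying spaces for the family of virtually cyclic subgroups}, Contemp. Math. \textbf{407} (2006).

\bibitem[KMN]{KMN} D.~H.~Kochloukova, C.~Mart\'inez-P\'erez and B.~E.~A.~Nucinkis, \emph{Cohomological finiteness conditions in Bredon cohomology}, Bull. Lond. Math. Soc. \textbf{43} (2011).

\bibitem[LS]{LS} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Mi]{Mi} M.~L.~Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Ne]{Ne} V.~Nekrashevych, \emph{Self-similar groups}, Amer. Math. Soc., 2005.

\bibitem[Ol]{Ol} A.~Yu.~Ol'shanskii, \emph{Geometry of defining relations in groups}, Kluwer, 1991.

\bibitem[OS]{OS} A.~Yu.~Ol'shanskii and M.~V.~Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES \textbf{96} (2002).

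\bibitem[Os]{Os} D.~Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. \textbf{172} (2010).

\bibitem[vPW1]{vPW1} T.~von Puttkamer and X.~Wu, \emph{On the finiteness of the classifying space for the family of virtually cyclic subgroups}, arXiv:1607.03790.

\bibitem[vPW2]{vPW2} T.~von Puttkamer and X.~Wu, \emph{Linear groups, conjugacy growth, and classifying spaces for families of subgroups}, arXiv:1704.05304.

\bibitem[vPW3]{vPW3} T.~von Puttkamer and X.~Wu, \emph{Some results related to finiteness properties of groups for families of subgroups}, arXiv:1807.10095.

\bibitem[Ro]{Ro} H.~Rogers, \emph{Theory of recursive functions and effective computability}, McGraw-Hill, 1967.

\bibitem[Sa]{Sa} M.~Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. \textbf{27} (2014).

\end{thebibliography}

\end{document}
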